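\documentclass[10pt,letterpaper]{article}
\usepackage{fullpage,times,parskip,amsmath,amssymb,amsthm,enumerate,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Polylogarithmic hardness of embedding into $\ell_1$,\\ with or without outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well an efficient algorithm can embed a finite metric into $\ell_1$ when a good embedding is known to exist. Semidefinite programming approximates the least distortion of an $n$-point metric within a factor $O(\sqrt{\log n})$. We prove that some power of $\log n$ is unavoidable. Unless NP has quasi-polynomial time algorithms, one cannot efficiently distinguish metrics that embed \emph{isometrically} into $\ell_1$ from metrics that need distortion $(\log n)^{1/120}$ even after any $n^{1-\eta}$ points are deleted, for any fixed $\eta>0$. Up to the exponent, this determines the distortion that a bicriteria algorithm for outlier embeddings into $\ell_1$ can guarantee, a question raised by Chawla and Sheridan.

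The main technical component is a linearization lemma. It shows that the smoothed gradient of a Lipschitz map, defined on a small family of \emph{staircase functions}, is close to a bounded combination of point evaluations. We combine this with a proof system whose local statistics can be computed without a witness.
\end{abstract}

\section{Introduction}

Embeddings into $\ell_1$ connect metric geometry with graph algorithms, because a finite metric lies in $\ell_1$ exactly when it is a nonnegative combination of cuts. Every $n$-point metric embeds into $\ell_1$ with distortion $O(\log n)$ \cite{Bourgain,LLR}, but a particular metric may embed far better. Finding a nearly optimal embedding of a given metric is one of the basic algorithmic problems of the area; see \cite[Problem 1]{Linial}. For the host space $\ell_2$ it is solved by semidefinite programming \cite{LLR}. For $\ell_1$ the best known approximation factor is $O(\sqrt{\log n})$, obtained by embedding into $\ell_2$ instead \cite{ALN,CNR}. To our knowledge, the published lower bounds concern only exact embeddability, which is NP-hard to decide \cite{AD}.

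Since a few corrupted points can determine the distortion, Sidiropoulos, Wang and Wang \cite{SWW} proposed allowing some points to be discarded. A \emph{$(k,c)$-outlier embedding} discards at most $k$ points and has distortion at most $c$ on the rest. Chawla and Sheridan \cite{CS} showed that if such an embedding into $\ell_2$ exists, then an $(O(k\log^2k),O(c))$-outlier embedding can be found in polynomial time. They asked which bicriteria guarantees are possible for other $\ell_p$ spaces. They also asked whether hardness can be proved beyond the isometric case, for distortions that are large constants or grow with $n$.

In this work we answer both questions for $\ell_1$, up to the exponent of $\log n$. Assuming that NP has no quasi-polynomial time algorithms, we show that no efficient algorithm achieves distortion $(\log n)^{1/120}$. This holds even if the input embeds isometrically with no outliers, and the algorithm is allowed $n^{1-\eta}$ outliers. The proof is a direct reduction from the PCP theorem and parallel repetition.

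\paragraph{Distances without a witness.}
A reduction for this problem has to write down \emph{all} distances of a metric that embeds well when the input formula is satisfiable, and it has to do so without knowing a satisfying assignment. We use secret sharing to construct a random proof whose local distributions do not depend on the assignment. The points of our metric are real-valued functions $F$ of a few proof bits, and the distance between $F$ and $F'$ is $\E|F-F'|$. The reduction can compute these numbers. If the formula is satisfiable, all the functions are random variables on one probability space, so the metric lies in $\ell_1$.

\paragraph{Linearization on staircase functions.}
For the converse we must recover a proof from an arbitrary embedding. We encode each local assignment $\sigma$ by a unit vector $v(\sigma)$, and consider the functions $F_x(\sigma)=\ip{x}{v(\sigma)}$. An intended coordinate of the embedding evaluates $F_x$ at one satisfying assignment $\sigma$, so its gradient in $x$ is $v(\sigma)$. We would like to show that the gradients of any embedding are bounded combinations of such vectors.

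A classical averaging argument would give this if the metric contained a fine net of \emph{all} functions of $\sigma$. For assignments with $L$ bits, such a net has size doubly exponential in $L$. Our main observation is that a much smaller family suffices: the functions that are of the form $F_x$, with separate choices of $x$, on each of the subtrees hanging off a single path in the binary tree of assignments. We push the gradient down the tree, smoothing at a finer scale at each level. A leaf is reached through only $L$ smoothing steps, so every function we use has a description of polynomial length. This is why the size of the metric is singly exponential in a power of the distortion.

\subsection*{Further related work}

\paragraph{Hardness for distortion and for cuts.}
Matou\v{s}ek and Sidiropoulos \cite{MS} proved polynomial hardness for the distortion of embeddings into $\R^d$ with $d$ fixed. Bhattiprolu \cite{Bha} proved almost polynomial hardness for the ratio between the $\ell_1$ and $\ell_2$ norms on a given subspace. Constant-factor hardness for sparsest cut follows from the Unique Games Conjecture \cite{CKKRS,KV}. Recent preprints of OpenAI prove that conjecture \cite{OAIugc} and constant-factor hardness for uniform sparsest cut \cite{OAIsc}. Sparsest cut is an optimization problem over the cut cone, whereas ours is an approximate membership problem. A graph with one sparse cut does not by itself supply a metric whose distances can all be preserved.

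We adapt two ideas from OpenAI's direct reduction for vertex cover \cite{OAIvc}: placing an independent game constraint on every pair of positions in a tuple, and reading short lists of answers from the gradient of a Lipschitz function. No theorem from these preprints is used.

\paragraph{Lipschitz extension.}
Averaging a Lipschitz map to obtain a linear one goes back to Lindenstrauss \cite{Lind}. It underlies lower bounds for Lipschitz extension, for example in \cite{JL,MM}. Our linearization lemma is a version of this argument that works on a sparse set. Upper bounds for extending $\ell_1$ embeddings to a few additional points appear in \cite{CS,CFST}.

\paragraph{Outlier embeddings.}
Besides the Euclidean algorithm of \cite{CS}, bicriteria algorithms are known for embedding unweighted graphs into the line \cite{ChuS} and for probabilistic embeddings into trees \cite{CFST}. The hardness results of \cite{SWW,CS} concern the number of outliers needed for an isometric embedding.

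\paragraph{Simulatable proofs.}
Hiding a witness from a few queries is the idea behind zero-knowledge PCPs \cite{DFKNS,KPT,GOS}. Broadbent and Grilo \cite{BG} used simulatable proofs to establish the hardness of a consistency problem for quantum marginals. We need only a very weak form of simulation, and we construct it directly.

\section{Definitions and main results}

\subsection*{Outlier embeddings and distortion}

\begin{definition}
A map $f$ from a metric space $(X,d)$ into $\ell_1$ has \emph{distortion at most $c$} if
\[
d(a,a')\le\|f(a)-f(a')\|_1\le c\cdot d(a,a')\qquad\text{for all }a,a'\in X.
\]
A \emph{$(k,c)$-outlier embedding} of $X$ is a map of distortion at most $c$ on $X\setminus K$, for some $K\subseteq X$ with $|K|\le k$.
\end{definition}

Input metrics are tables of rational numbers. The dimension of an embedding is unrestricted. A norm without a subscript is Euclidean. Every finite subset of $\ell_1$ has an isometric representation with finitely many coordinates, in which coordinate $\omega$ takes only two values, $0$ and some $w_\omega>0$. This is the usual decomposition into cuts \cite{DL}.

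\subsection*{Standard tools}

The \emph{value} of a two-prover game is the largest probability with which two noncommunicating provers can be accepted. Shared or private randomness does not increase it.

\begin{fact}[PCP theorem \cite{AS,ALMSS}]\label{f:pcp}
There are $\delta_0>0$ and a polynomial time map from 3-CNF formulas to 3-CNF formulas with three distinct variables in each clause, such that the following holds. A satisfiable input gives a satisfiable output. For an unsatisfiable input, every assignment violates at least a $\delta_0$ fraction of the output clauses.
\end{fact}

\begin{fact}[Parallel repetition \cite{Raz}]\label{f:raz}
If a game has value at most $1-\delta_1$ and answers of at most $b$ bits, then its $R$-fold repetition has value at most $2^{-\delta R}$, where $\delta>0$ depends only on $\delta_1$ and $b$.
\end{fact}

\begin{fact}[Gaussian inequalities]\label{f:gauss}
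Let $x,x'$ be standard Gaussian vectors in $\R^M$.
\begin{enumerate}[(a)]
\item If $x,x'$ have correlation $\rho\in[0,1]$ and $\Pr[x\in A]=p$, then $\Pr[x,x'\in A]\le p^{2/(1+\rho)}$. This is a standard consequence of hypercontractivity \cite{Nelson}.
\item If $x,x'$ are independent and $g$ is smooth with bounded gradient, then $\E|g(x)-g(x')|\le\sqrt{\pi/2}\,\E\|\nabla g(x)\|$ \cite{Pisier}.
\end{enumerate}
\end{fact}

\subsection*{Main results}

\paragraph{Hardness of approximation.}
Write $\mathrm{QP}$ for deterministic time $2^{(\log n)^{O(1)}}$.

\begin{thm}\label{t:main}
Let $\gamma=1/120$ and fix $\eta\in(0,1)$. Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no polynomial time algorithm can distinguish the following cases for an $n$-point metric.
\begin{itemize}
\item \textbf{Yes:} the metric embeds isometrically into $\ell_1$.
\item \textbf{No:} the metric has no $\big(n^{1-\eta},(\log n)^{\gamma}\big)$-outlier embedding into $\ell_1$.
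\end{itemize}
In particular, the least $\ell_1$ distortion cannot be approximated within a factor $(\log n)^\gamma$.
\end{thm}

This follows from a reduction in which the distortion is a parameter.

\begin{thm}\label{t:red}
There is a deterministic algorithm that takes a 3-CNF formula $\varphi$ of size $s\ge2$ and integers $D\ge2$, $B\ge1$, and outputs a metric on a set $X\times[B]$ with the following properties. The set $X$ does not depend on $B$. Its size is at most $\exp(O(D^{117}\log s))$, and the running time is polynomial in $B$ and this bound.
\begin{enumerate}[(a)]
\item If $\varphi$ is satisfiable, the metric embeds isometrically into $\ell_1$.
\item If $\varphi$ is unsatisfiable, the metric has no $(B-1,D)$-outlier embedding into $\ell_1$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $D=\lceil\log_2 s\rceil$ and $B=|X|^{\lceil1/\eta\rceil}$. Then $n=B|X|$ satisfies $n^{1-\eta}<B$ and $\log n=O(D^{118})$. For large $s$ we have $(\log n)^{\gamma}\le D$, and the reduction runs in quasi-polynomial time. A distinguishing algorithm would therefore put 3SAT in QP.
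\end{proof}

\paragraph{Outlier embeddings.}
Because the Yes case has $k=0$ and $c=1$, no dependence on $k$ and $c$ can get around the lower bound.

\begin{cor}
Fix any function $g$, and constants $\eta\in(0,1)$ and $\gamma'<1/120$. Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no polynomial time algorithm finds a
\[
\big(g(k,c)\,n^{1-\eta},\ g(k,c)(\log n)^{\gamma'}\big)\text{-outlier embedding}
\]
into $\ell_1$ for every $n$-point metric that admits a $(k,c)$-outlier embedding into $\ell_1$.
\end{cor}

\begin{proof}
Run the algorithm with $k=0$ and $c=1$, and check its output. For large $n$ this distinguishes the two cases of Theorem \ref{t:main}, with $\eta/2$ in place of $\eta$.
\end{proof}

Known results match this up to the exponent. Every $n$-point subset of $\ell_1$ embeds into $\ell_2$ with distortion $O(\sqrt{\log n})$ \cite{CNR}. So if a $(k,c)$-outlier embedding into $\ell_1$ exists, the algorithm of \cite{CS} finds an $(O(k\log^2(k+2)),O(c\sqrt{\log n}))$-outlier embedding into $\ell_2$. A random projection then carries it into $\ell_1$ with constant loss.

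\section{The reduction}\label{s:red}

In this section we construct the metric of Theorem \ref{t:red} and prove part (a). Sections \ref{s:grad} and \ref{s:dec} prove part (b).

\subsection{A game with known local distributions}

For a set $I$ of Boolean constraints, let $\nu_I$ be the uniform distribution on those assignments to the variables of $I$ that satisfy $I$.

\begin{lem}\label{l:zk}
There is a polynomial time map from a 3-CNF formula $\varphi$ to a list of constraints, called \emph{checks}, each on exactly $66$ Boolean variables, with the following properties.
\begin{enumerate}[(a)]
\item If $I\subseteq I'$ are sets of at most three checks, then $\nu_{I'}$ is well defined and has marginal $\nu_I$.
\item If $\varphi$ is satisfiable, then some distribution $\nu$ on assignments to all variables has marginal $\nu_I$ for every set $I$ of at most three checks.
\item If $\varphi$ is unsatisfiable, then every assignment violates at least a $\delta_0/64$ fraction of the checks.
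\end{enumerate}
\end{lem}

\begin{proof}
First apply Fact \ref{f:pcp}. We work over $\mathbb F_2$ and write each variable as the sum of four new variables, its \emph{shares}. The indicator that a clause $C$ is violated is a product of three factors, each a variable plus a constant. Absorbing the constants into the first shares and expanding, we write this indicator as $\sum_{i\in[4]^3}t_{C,i}$. Each term $t_{C,i}$ depends on one share of each variable of $C$.

For each $C$, introduce a variable $e_{C,\{i,i'\}}$ for every edge of the complete graph on $[4]^3$. The check $(C,i)$ is
\[
\sum_{i'\ne i}e_{C,\{i,i'\}}=t_{C,i}.
\]
It involves $63+3$ variables. Summing the $64$ checks of $C$ gives $\sum_it_{C,i}=0$, so together they imply that $C$ is satisfied. This proves (c).

In a set of at most three checks, each check contains an edge variable that occurs in none of the others. Hence, when a check is added, every satisfying assignment has the same positive number of satisfying extensions. This proves (a).

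For (b), share each bit of a satisfying assignment uniformly at random. Then choose the edge variables uniformly among the solutions of all checks. Solutions exist, because any prescription of degree parities with even sum can be realized by a subgraph of a connected graph.

Fix $I$ with $|I|\le3$. Its checks read at most three shares of each variable, so the shares they read are uniform and independent. Now condition on all shares. Any solution of $I$ on the edge variables of $I$ extends to a solution of all checks. Indeed, for each clause the remaining checks prescribe parities with even sum in a complete graph on at least $61$ vertices. By linearity, the edge variables of $I$ are therefore uniform among the solutions of $I$. The number of these solutions does not depend on the shares, so the marginal is $\nu_I$.
\end{proof}

Consider the following game. The referee picks a random check and a random variable in it. The left prover receives the check and must answer with an assignment that satisfies it. The right prover receives the variable and must answer with the same value for it. Let $\mathcal G$ be the $R$-fold repetition of this game, with questions denoted $(U,V)$. By Lemma \ref{l:zk}(c) and Fact \ref{f:raz}, there is an absolute constant $\delta>0$ such that
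\begin{equation}\label{e:value}
\varphi\text{ unsatisfiable}\quad\Longrightarrow\quad \operatorname{value}(\mathcal G)\le2^{-\delta R}.
\end{equation}

\subsection{Tuples and staircase functions}

Table \ref{tab:par} lists the parameters. They depend only on $D$, and we have not tried to optimize them.

\begin{table}[h]
\centering
\begin{tabular}{l|l|l}
parameter & value & role\\\hline
$\eps$ & $1/(100D)$ & coarsest smoothing scale\\
$\theta$ & $1/(576D^2)$ & correlation threshold\\
$\tau$ & $\theta^2/18$ & bias of the code\\
$R$ & least integer with $2^{-\delta R}<\tau^2\theta^3/(192D)$ & number of repetitions\\
$q$ & $(2^{51}D^9)^2$ & number of positions\\
$P,\ L$ & $66Rq,\ \ 66R\binom q2$ & bits per position, bits per tuple\\
$m,\ M$ & $\lceil\sqrt{2(P+1)}/\tau\rceil^2,\ \ qm$ & code length, total dimension\\
$\lambda,\ \eps_l$ & $1/(2L\sqrt{Mq}),\ \ \eps\lambda^l$ & smoothing scale at depth $l$\\
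$\zeta$ & $2^{-L}\eps_L/(12\sqrt{Mq})$ & precision
\end{tabular}
\caption{The parameters of the reduction. Both $q$ and $M$ are perfect squares.}
\label{tab:par}
\end{table}

\paragraph{Tuples.}
A \emph{tuple} $Q$ assigns a possible question pair $(U_{ij},V_{ij})$ of $\mathcal G$ to every pair $i<j$ in $[q]$. In a \emph{random tuple} these pairs are drawn independently, as the referee draws them. Position $i$ holds $U_{ij}$ and position $j$ holds $V_{ij}$. We write $Q_i$ for the list of the $q-1$ questions held by position $i$.

We use $R\binom q2$ disjoint copies of the system in Lemma \ref{l:zk}, one for each pair $i<j$ and each of the $R$ repetitions. A tuple thus contains one check from each copy and involves exactly $L$ variables. We order these variables and identify their assignments with $\{0,1\}^L$.

Any three tuples $Q,Q',Q''$ use at most three checks from each copy. Let $\mu_{Q,Q',Q''}$ be the product over the copies of the corresponding distributions $\nu_I$. Define $\mu_{Q,Q'}$ and $\mu_Q$ in the same way. By Lemma \ref{l:zk}(a), these distributions are consistent under taking marginals. Every assignment in the support of $\mu_Q$ satisfies all checks of $Q$.

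\paragraph{Encoding assignments.}
Choose unit vectors $u_b\in\{\pm1/\sqrt m\}^m$, for $b\in\{0,1\}^P$, such that $|\ip{u_b}{u_{b'}}|\le\tau$ whenever $b\ne b'$. A greedy search finds them in time $2^{O(m)}$. Indeed, by Hoeffding's inequality, each chosen vector excludes at most a fraction $2e^{-m\tau^2/2}<2^{-P}$ of the candidates.

For an assignment $\sigma\in\{0,1\}^L$ to the variables of $Q$, let $\sigma_i\in\{0,1\}^P$ list the values of the variables in $Q_i$. We list them in an order determined by $Q_i$ and pad with zeros. Define
\[
v_Q(\sigma)=\frac{1}{\sqrt q}\,(u_{\sigma_1},\dots,u_{\sigma_q})\in\R^M,
\qquad
F_{Q,x}(\sigma)=\ip{x}{v_Q(\sigma)}\quad(x\in\R^M).
\]
Note that $v_Q(\sigma)$ is a unit vector.

\begin{definition}
A string $\pi\in\{0,1\}^L$ partitions $\{0,1\}^L$ into $L+1$ cells. For $l\le L$, cell $l$ consists of the strings that first differ from $\pi$ at bit $l$. Cell $L+1$ is $\{\pi\}$. The \emph{staircase function} on $Q$ with path $\pi$ and coefficients $x_1,\dots,x_{L+1}\in\R^M$ is the function that equals $F_{Q,x_l}$ on cell $l$.
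\end{definition}

For staircase functions $F$ on $Q$ and $F'$ on $Q'$, put
\[
d(F,F')=\E_{\mu_{Q,Q'}}|F-F'|.
\]
Any three functions can be evaluated under a common distribution $\mu_{Q,Q',Q''}$. So $d$ satisfies the triangle inequality, whether or not $\varphi$ is satisfiable. Algorithm \ref{a:red} restricts $d$ to a finite grid.

\begin{algorithm}[h]
\caption{Constructing the metric}\label{a:red}
\textbf{Input:} A formula $\varphi$ and integers $D,B$.\\
\textbf{Output:} A metric $d'$ on $X\times[B]$.
\begin{algorithmic}[1]
\State Construct the checks of Lemma \ref{l:zk} and the vectors $u_b$.
\State $\Gamma\gets\{x\in(\zeta/\sqrt M)\,\mathbb Z^M:\|x\|\le4M/\zeta\}$.
\For{each tuple $Q$}
\State $X_Q\gets$ the staircase functions on $Q$ with all coefficients in $\Gamma$.
\EndFor
\State $X\gets$ the disjoint union of the sets $X_Q$.
\State For distinct points $(F,i),(F',i')$ of $X\times[B]$, output $d'((F,i),(F',i'))=d(F,F')+\zeta$.
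\end{algorithmic}
\end{algorithm}

\subsection{Size and completeness}

We have $R=O(\log D)$, $L=O(D^{36}\log D)$, $M=O(D^{44}\log D)$ and $\log(1/\zeta)=O(L\log D)$. Hence
\[
\log|X_Q|\le L+(L+1)\log|\Gamma|=O(L^2M\log D)=O(D^{117}).
\]
There are $s^{O(L)}$ tuples. Each distance is a rational number that can be computed by summing over at most $2^{2L}$ assignments. This gives the size and time bounds in Theorem \ref{t:red}.

\begin{proof}[Proof of Theorem \ref{t:red}(a)]
Sample every copy of the variables independently from the distribution $\nu$ of Lemma \ref{l:zk}(b). All points of $X$ become random variables on one finite probability space, and $d$ is their $L_1$ distance. The metric $d'$ adds a multiple of the equilateral metric, which also lies in $\ell_1$.
\end{proof}

\section{Gradients of an embedding}\label{s:grad}

From now on we assume that $(X\times[B],d')$ has a $(B-1,D)$-outlier embedding into $\ell_1$. At least one copy of each point of $X$ is not an outlier. Choosing one such copy for each point gives a map $f:X\to\ell_1$ with
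\[
d(F,F')\le\|f(F)-f(F')\|_1\le D\,(d(F,F')+\zeta).
\]
We may assume that $f$ has finitely many coordinates $\omega$, and that coordinate $\omega$ takes values in $\{0,w_\omega\}$.

We first extend $f$ from the grid to all staircase functions. For a staircase function $F$ on $Q$, let $f_Q(F)$ be the value of $f$ at the point of $X_Q$ nearest to $F$, with ties broken in a fixed order. Thus $f_Q(F)$ depends only on the values of $F$ on the support of $\mu_Q$. Put $e(F)=d(F,X_Q)+\zeta$. For $F$ on $Q$ and $F'$ on $Q'$, the triangle inequality gives
\begin{equation}\label{e:lip}
d(F,F')-e(F)-e(F')\le\|f_Q(F)-f_{Q'}(F')\|_1\le D\big(d(F,F')+e(F)+e(F')\big).
\end{equation}

Every random staircase function below has a fixed path, and each of its coefficients has distribution $\mathcal N(0,\beta I_M)$ for some $\beta\le2$. For such a function,
\begin{equation}\label{e:round}
\big(\E e(F)^2\big)^{1/2}\le3\zeta.
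\end{equation}
To see this, round a coefficient $x$ toward zero to a point of $\Gamma$ if $\|x\|\le4M/\zeta$, and replace it by $0$ otherwise. The error is at most $\zeta+\|x\|^2\zeta/(4M)$. This has $L_2$ norm at most $2\zeta$, since $\E\|x\|^4\le12M^2$. Finally, $d(F,X_Q)$ is at most a fixed weighted average of these errors over the cells.

Throughout, $x,x',\xi$ are independent standard Gaussian vectors in $\R^M$. Let $f_{Q,\omega}$ be coordinate $\omega$ of $f_Q$, and define
\[
h_{Q,\omega}(x)=f_{Q,\omega}(F_{Q,x}),\qquad
y_{Q,\omega}(x)=\nabla_x\E_\xi h_{Q,\omega}(x+\eps\xi)=\frac1\eps\E_\xi\big[\xi\,h_{Q,\omega}(x+\eps\xi)\big].
\]
Let $p_{Q,\omega}$ be the smaller of $\Pr[h_{Q,\omega}(x)=0]$ and $\Pr[h_{Q,\omega}(x)=w_\omega]$. We call $\omega$ \emph{balanced for $Q$} if $p_{Q,\omega}\ge p_0:=4^{-1/\eps^2}$.

We need three properties of the gradients $y_{Q,\omega}$. They are not too small, they barely change when one position changes, and they are close to combinations of encoded satisfying assignments. We state these properties here and prove them in the following subsections.

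\begin{lem}\label{l:mass}
For every tuple $Q$,
\[
\sum_{\omega\text{ balanced for }Q}\E_x\|y_{Q,\omega}(x)\|\ge\frac12,
\qquad
\sum_{\omega\text{ balanced for }Q}w_\omega\le\frac{2D}{p_0}.
\]
\end{lem}

\begin{lem}\label{l:stable}
If $Q_i=Q'_i$ for all positions $i$ except one, then
\[
\sum_{\omega\text{ balanced for }Q}\E_x\|y_{Q,\omega}(x)-y_{Q',\omega}(x)\|\le\frac{\theta^3}{128}.
\]
\end{lem}

\begin{lem}[Linearization]\label{l:lin}
For every tuple $Q$ we can write
\[
y_{Q,\omega}(x)=\sum_{\sigma\in\operatorname{supp}\mu_Q}a_\omega(x,\sigma)\,v_Q(\sigma)+r_\omega(x),
\]
where $a_\omega$ and $r_\omega$ are measurable and
\[
\sum_\omega\sum_\sigma\E_x|a_\omega(x,\sigma)|\le2D,
\qquad
\sum_\omega\E_x\|r_\omega(x)\|\le\frac D{\sqrt q}.
\]
\end{lem}

\subsection{Proofs of the size and stability bounds}

\begin{proof}[Proof of Lemma \ref{l:mass}]
We drop $Q$ from the notation. Since $v(\sigma)$ is a unit vector, $\E d(F_x,F_{x'})=2/\sqrt\pi$. By \eqref{e:lip} and \eqref{e:round},
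\begin{equation}\label{e:var}
1.1\le\sum_\omega\E|h_\omega(x)-h_\omega(x')|\le2D.
\end{equation}
The term for $\omega$ equals $2w_\omega p_\omega(1-p_\omega)$, which lies between $w_\omega p_\omega$ and $2w_\omega p_\omega$. The upper bound in \eqref{e:var} therefore gives the second claim.

Next we show that unbalanced coordinates contribute little to \eqref{e:var}. Let $x''$ be a standard Gaussian vector whose correlation with $x$ is $1-\eps^2$. Suppose $p_\omega<p_0$. By Fact \ref{f:gauss}(a), the probability that $h_\omega$ takes its rarer value at both $x$ and $x''$ is at most $p_\omega^{1+\eps^2/2}\le p_\omega/2$. Hence $\E|h_\omega(x)-h_\omega(x'')|\ge w_\omega p_\omega$. Since $\E d(F_x,F_{x''})=2\eps/\sqrt\pi$, we get
\[
\sum_{\omega\text{ unbalanced}}2w_\omega p_\omega\le2D\big(2\eps/\sqrt\pi+6\zeta\big)\le0.03.
\]

Finally, let $\bar h_\omega(x)=\E_\xi h_\omega(x+\eps\xi)$. Again by \eqref{e:lip} and \eqref{e:round},
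\[
\sum_\omega\E|h_\omega(x)-\bar h_\omega(x)|\le D(\eps+6\zeta)\le0.015.
\]
It follows that the sum of $\E|\bar h_\omega(x)-\bar h_\omega(x')|$ over the balanced coordinates is at least $1.1-0.03-2(0.015)\ge1$. Applying Fact \ref{f:gauss}(b) to each $\bar h_\omega$ gives the first claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:stable}]
Under $\mu_{Q,Q'}$, the vectors $v_Q$ and $v_{Q'}$ agree outside one block, because the other positions read the same variables. They are therefore at distance at most $2/\sqrt q$. Put $\Delta_\omega=h_{Q,\omega}-h_{Q',\omega}$. By \eqref{e:lip} and \eqref{e:round},
\[
\sum_\omega\E_{x,\xi}|\Delta_\omega(x+\eps\xi)|\le D\big(2/\sqrt q+6\zeta\big)\le3D/\sqrt q.
\]

Fix $x$ and a unit vector $u$. We split the expectation according to whether $|\ip\xi u|\le2/\eps$. Using $|\Delta_\omega|\le w_\omega$ on the tail, we obtain
\[
\eps\,\ip{y_{Q,\omega}(x)-y_{Q',\omega}(x)}{u}
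=\E_\xi\big[\ip\xi u\,\Delta_\omega(x+\eps\xi)\big]
\le\frac2\eps\E_\xi|\Delta_\omega(x+\eps\xi)|+w_\omega e^{-2/\eps^2}.
\]
Now take the supremum over $u$, average over $x$, and sum over the coordinates that are balanced for $Q$. Note that $e^{-2/\eps^2}/p_0\le e^{-6000D^2}\le1/\sqrt q$. By the second claim of Lemma \ref{l:mass}, the total is at most
\[
\frac1\eps\left(\frac{6D}{\eps\sqrt q}+\frac{2D}{\sqrt q}\right)
\le\frac{7D}{\eps^2\sqrt q}=\frac{7\cdot10^4}{2^{51}D^6}\le\frac{\theta^3}{128}.\qedhere
\]
\end{proof}

\subsection{Proof of the linearization lemma}

\begin{proof}[Proof of Lemma \ref{l:lin}]
We again drop $Q$ from the notation. View the bit strings $\alpha$ of length at most $L$ as the nodes of a binary tree. Let $\mathbf 1_\alpha$ be the indicator of the assignments with prefix $\alpha$, and let $\mu(\alpha)$ be their total probability. Give each node an independent standard Gaussian vector $\xi_\alpha\in\R^M$, and define
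\[
\Xi_\alpha=\eps_{|\alpha|}\,F_{\xi_\alpha}\mathbf 1_\alpha,\qquad
Z_\emptyset=F_x+\Xi_\emptyset,\qquad
Z_{\alpha0}=Z_{\alpha1}=Z_\alpha+\Xi_{\alpha0}+\Xi_{\alpha1}.
\]
Thus $Z_\alpha$ has received noise only at the nodes on the path to $\alpha$ and at their siblings. It is a staircase function with respect to any path through $\alpha$. Its coefficients have variance at most $1+\sum_l\eps_l^2\le2$, so \eqref{e:round} applies. The same holds for $Z_\sigma-\Xi_\sigma$ when $\sigma$ is a leaf.

For fixed $x$, define
\[
Y_{\alpha,\omega}=\frac1{\eps_{|\alpha|}}\E\big[\xi_\alpha f_\omega(Z_\alpha)\big]\in\R^M,
\]
where the expectation is over the noise vectors. At the root, $Y_{\emptyset,\omega}=y_\omega(x)$. We will show that these vectors are nearly additive over children, and that at a leaf $\sigma$ they are parallel to $v(\sigma)$.

\emph{Internal nodes.} Let $|\alpha|=l<L$. The function $Z_{\alpha0}$ depends on $\xi_\alpha,\xi_{\alpha0},\xi_{\alpha1}$ only through the two vectors
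\[
\eps_l\xi_\alpha+\eps_{l+1}\xi_{\alpha0}\qquad\text{and}\qquad\eps_l\xi_\alpha+\eps_{l+1}\xi_{\alpha1}.
\]
The centered Gaussian vector $\xi_\alpha/\eps_l-(\xi_{\alpha0}+\xi_{\alpha1})/\eps_{l+1}$ is uncorrelated with both of them, and hence is independent of $Z_{\alpha0}$. Since $Z_{\alpha0}=Z_{\alpha1}$, this gives the exact identity
\[
Y_{\alpha0,\omega}+Y_{\alpha1,\omega}=\frac1{\eps_l}\E\big[\xi_\alpha f_\omega(Z_{\alpha0})\big].
\]
The failure of additivity at $\alpha$ is therefore
\[
r_{\alpha,\omega}:=Y_{\alpha,\omega}-Y_{\alpha0,\omega}-Y_{\alpha1,\omega}
=\frac1{\eps_l}\E\big[\xi_\alpha\big(f_\omega(Z_\alpha)-f_\omega(Z_{\alpha0})\big)\big].
\]
The distance $d(Z_\alpha,Z_{\alpha0})$ is independent of $\xi_\alpha$ and has mean at most $\eps_{l+1}\mu(\alpha)$. We now apply \eqref{e:lip}, and bound the rounding terms by Cauchy--Schwarz and \eqref{e:round}. As $\E\|\xi_\alpha\|^2=M$, we get
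\[
\sum_\omega\E_x\|r_{\alpha,\omega}\|\le\frac{D\sqrt M}{\eps_l}\big(\eps_{l+1}\mu(\alpha)+6\zeta\big).
\]
Let $r_\omega=\sum_{|\alpha|<L}r_{\alpha,\omega}$. The probabilities $\mu(\alpha)$ sum to $1$ on each level, and there are fewer than $2^L$ internal nodes. Hence
\[
\sum_\omega\E_x\|r_\omega\|\le D\sqrt M\left(L\lambda+\frac{6\cdot2^L\zeta}{\eps_L}\right)=\frac D{\sqrt q}.
\]
Telescoping down the tree gives $y_\omega(x)=r_\omega+\sum_{\sigma\in\{0,1\}^L}Y_{\sigma,\omega}$.

\emph{Leaves.} The function $Z_\sigma$ depends on $\xi_\sigma$ only through the standard normal variable $g=\ip{\xi_\sigma}{v(\sigma)}$. Also, $Z_\sigma-\Xi_\sigma$ is independent of $\xi_\sigma$. It follows that $Y_{\sigma,\omega}=a_\omega(x,\sigma)\,v(\sigma)$, where
\[
a_\omega(x,\sigma)=\frac1{\eps_L}\E\big[g\,\big(f_\omega(Z_\sigma)-f_\omega(Z_\sigma-\Xi_\sigma)\big)\big].
\]
If $\mu(\sigma)=0$, the two functions agree on the support of $\mu$, and so $a_\omega(x,\sigma)=0$. In general, their distance is $\eps_L|g|\,\mu(\sigma)$. By \eqref{e:lip} and \eqref{e:round},
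\[
\sum_\omega\E_x|a_\omega(x,\sigma)|\le D\big(\mu(\sigma)+6\zeta/\eps_L\big).
\]
The sum of these bounds over the $2^L$ leaves is at most $2D$.
\end{proof}

\section{From gradients to prover strategies}\label{s:dec}

We now use the three lemmas to win the game $\mathcal G$ with probability more than $2^{-\delta R}$. By \eqref{e:value}, this proves Theorem \ref{t:red}(b).

Let $\mathcal T$ be the set of pairs $t=(\omega,x)$, with counting measure on $\omega$ and Gaussian measure on $x$. All integrals below use this measure. We write $y_Q(t)=y_{Q,\omega}(x)$ and split this vector into $q$ blocks:
\[
y_Q(t)=\frac1{\sqrt q}\big(z_{Q,1}(t),\dots,z_{Q,q}(t)\big),\qquad z_{Q,i}(t)\in\R^m.
\]
With the decomposition of Lemma \ref{l:lin}, put
\[
N_Q(t)=\sum_\sigma|a_\omega(x,\sigma)|+\sqrt q\,\|r_\omega(x)\|.
\]
Since each $u_b$ is a unit vector, we have
\begin{equation}\label{e:N}
\|z_{Q,i}(t)\|\le N_Q(t)\ \text{ for all }i,\qquad
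\|y_Q(t)\|\le N_Q(t),\qquad
\int_{\mathcal T}N_Q\le3D.
\end{equation}

\subsection{One assignment correlates with many positions}

\begin{lem}\label{l:heavy}
For every $Q$ there is a set $\mathcal T_Q\subseteq\mathcal T$, containing only coordinates balanced for $Q$, such that $N_Q>0$ on $\mathcal T_Q$ and $\int_{\mathcal T_Q}N_Q\ge1/4$. Moreover, for each $t\in\mathcal T_Q$ there is an assignment $\sigma=\sigma(Q,t)\in\operatorname{supp}\mu_Q$ such that at least $\theta q$ positions $i$ satisfy
\begin{equation}\label{e:heavy}
|\ip{z_{Q,i}(t)}{u_{\sigma_i}}|\ge\theta N_Q(t).
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal T_Q$ consist of those $t=(\omega,x)$ for which $\omega$ is balanced and $\|y_Q(t)\|\ge N_Q(t)/(12D)>0$. By Lemma \ref{l:mass} and \eqref{e:N},
\[
\int_{\mathcal T_Q}N_Q\ge\int_{\mathcal T_Q}\|y_Q\|\ge\frac12-\frac{3D}{12D}=\frac14.
\]
Fix $t\in\mathcal T_Q$ and suppress it from the notation. Since $\sqrt q\ge24D$, we have $\|r\|\le N/\sqrt q\le\|y\|/2$. Hence
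\[
\frac{\|y\|^2}2\le\ip y{y-r}\le N\cdot\max_{\sigma\in\operatorname{supp}\mu_Q}|\ip y{v_Q(\sigma)}|.
\]
For the first maximizing $\sigma$ in lexicographic order,
\[
\frac1q\sum_i|\ip{z_i}{u_{\sigma_i}}|\ge|\ip y{v_Q(\sigma)}|\ge\frac N{288D^2}=2\theta N.
\]
Each term is at most $N$, so at least a $\theta$ fraction of the terms are at least $\theta N$.
\end{proof}

For a nonzero $z\in\R^m$, define
\[
\operatorname{List}(z)=\{b\in\{0,1\}^P:|\ip z{u_b}|\ge\theta\|z\|/3\}.
\]
This list has at most $1/\tau$ elements. Indeed, suppose it has $J$ elements, and add their vectors with the signs of their correlations with $z$. This gives $J\theta/3\le\sqrt{J+J^2\tau}$. Since $\theta^2/9=2\tau$, we obtain $J\le1/\tau$.

\subsection{The strategy}

The provers place their questions inside a random tuple. Neither prover knows the whole tuple, so each resamples the one position it cannot see. They then try to select the same $t$ by correlated sampling, as in \cite{KT}. The details are in Algorithm \ref{a:dec}.

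\begin{algorithm}[h]
\caption{A strategy for $\mathcal G$}\label{a:dec}
\textbf{Input:} The left prover has $U$ and the right prover has $V$.\\
\textbf{Shared randomness:} A uniform pair $i<j$ in $[q]$; independent question pairs for all other pairs of positions; and a Poisson process of points $(t,\text{height},\text{time})$ in $\mathcal T\times(0,\infty)^2$ with the product intensity.
\begin{algorithmic}[1]
\State Let $Q$ denote the tuple that has $(U,V)$ on the pair $i<j$ and the shared questions elsewhere.
\State The left prover knows every position of $Q$ except $j$. It draws $Q'$ from the law of a random tuple conditioned on those positions, and sets $z'=z_{Q',i}$.
\State The right prover knows every position except $i$. It draws $Q''$ in the same way, and sets $z''=z_{Q'',j}$.
\State Among the Poisson points with height at most $\|z'(t)\|$, the left prover takes the earliest. It picks a uniform element of $\operatorname{List}(z'(t))$ and answers with the bits that correspond to $U$.
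\State The right prover does the same with $z''$ and $V$.
\State A prover that finds no point, or an empty list, answers arbitrarily.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{t:red}(b)]
The tuple $Q$ is a random tuple and is independent of the pair $i<j$. Given $i,j,Q,Q',Q''$, let $\mathcal T^*$ be the set of $t\in\mathcal T_Q$ such that \eqref{e:heavy} holds at both $i$ and $j$, and
\begin{equation}\label{e:close}
\|z'(t)-z_{Q,i}(t)\|\le\frac\theta2N_Q(t),\qquad
\|z''(t)-z_{Q,j}(t)\|\le\frac\theta2N_Q(t).
\end{equation}
We first show that
\begin{equation}\label{e:good}
\E\int_{\mathcal T^*}N_Q\ge\frac{\theta^2}{16}.
\end{equation}
Fix $Q$ and $t\in\mathcal T_Q$. By Lemma \ref{l:heavy}, both $i$ and $j$ satisfy \eqref{e:heavy} with probability at least $\theta(\theta q-1)/q\ge\theta^2/2$. So before we impose \eqref{e:close}, the expected integral is at least $\theta^2/8$.

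To bound the loss from \eqref{e:close}, let $Q^{(j)}$ be obtained from $Q$ by resampling position $j$ conditioned on the other positions. The law of $(Q,Q^{(j)})$ does not involve $i$. For every $t$, Cauchy--Schwarz gives
\[
\frac1{q-1}\sum_{i\ne j}\|z_{Q,i}(t)-z_{Q^{(j)},i}(t)\|\le2\,\|y_Q(t)-y_{Q^{(j)}}(t)\|.
\]
Integrate this over $\mathcal T_Q$ and apply Lemma \ref{l:stable}. Each ordered pair of distinct positions occurs once, for either the left prover or the right prover. Hence
\[
\E\int_{\mathcal T_Q}\Big(\|z'-z_{Q,i}\|+\|z''-z_{Q,j}\|\Big)\le4\cdot\frac{\theta^3}{128}.
\]
Wherever \eqref{e:close} fails, the integrand exceeds $\theta N_Q/2$. The expected integral of $N_Q$ over those points is therefore at most $(2/\theta)(\theta^3/32)=\theta^2/16$. This proves \eqref{e:good}.

Now let $t\in\mathcal T^*$ and $\sigma=\sigma(Q,t)$. By \eqref{e:N}, \eqref{e:heavy} and \eqref{e:close},
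\[
\frac\theta2N_Q(t)\le|\ip{z'(t)}{u_{\sigma_i}}|\le\|z'(t)\|\le\frac32N_Q(t).
\]
Thus $\sigma_i\in\operatorname{List}(z'(t))$. In the same way, $\sigma_j\in\operatorname{List}(z''(t))$ and $\|z''(t)\|\ge\theta N_Q(t)/2$. If both provers select this $t$, then they pick $\sigma_i$ and $\sigma_j$ with probability at least $\tau^2$. Since $Q'_i=Q_i$ and $Q''_j=Q_j$, their answers are then the values that $\sigma$ gives to $U$ and $V$. The assignment $\sigma$ satisfies all checks of $Q$, so the referee accepts.

It remains to bound the probability that the provers select a common $t\in\mathcal T^*$. Consider the earliest Poisson point with height at most $\max(\|z'(t)\|,\|z''(t)\|)$. It is uniformly distributed in this region, whose measure is at most $6D$ by \eqref{e:N}. If its height is also at most the minimum of the two norms, then both provers take it. So the probability in question is at least
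\[
\frac1{6D}\int_{\mathcal T^*}\min(\|z'\|,\|z''\|)\ge\frac\theta{12D}\int_{\mathcal T^*}N_Q.
\]
Combining this with \eqref{e:good}, the provers win with probability at least
\[
\tau^2\cdot\frac\theta{12D}\cdot\frac{\theta^2}{16}=\frac{\tau^2\theta^3}{192D}>2^{-\delta R}.
\]
By \eqref{e:value}, the formula $\varphi$ is satisfiable.
\end{proof}

\section{Conclusion}

We have shown that, unless $\mathrm{NP}\subseteq\mathrm{QP}$, the distortion that an efficient algorithm can guarantee for isometrically $\ell_1$-embeddable metrics lies between $(\log n)^{1/120}$ and $O(\sqrt{\log n})$. Allowing $n^{1-\eta}$ outliers does not remove the lower bound. Several questions remain open.

\begin{itemize}
\item Is the correct exponent $1/2$? Our exponent is far from this value, and we do not see how to reach it with the present construction.
\item Does a polylogarithmic lower bound follow from $\mathrm P\ne\mathrm{NP}$ alone? Our reduction takes time $s^{\operatorname{poly}(D)}$, because a tuple contains $\operatorname{poly}(D)$ independent questions.
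\item Does a polylogarithmic lower bound hold for $\ell_p$ when $1<p<\infty$ and $p\ne2$? Lemma \ref{l:lin} uses the fact that $L_1$ distances add over disjoint sets, and so it is specific to $p=1$.
\item Does the polylogarithmic lower bound survive the deletion of a constant fraction of the points?
\end{itemize}

\end{document}
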